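\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Ad}{Ad}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\H{\mathbb H}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\T{\mathcal T}
\def\X{\mathcal X}
\def\Thick{\mathrm{Thick}}

\title{Kleinian groups, random slices and relative hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely presented torsion-free Kleinian group in dimension four has finitely many cusps of rank at least two, and is hyperbolic relative to them. In particular, every complete hyperbolic $4$-manifold with finitely presented fundamental group has finite homotopy type, and finitely presented subgroups of closed hyperbolic $4$-manifold groups are word hyperbolic. The same theorem holds in all dimensions when the critical exponent is less than three. The proof estimates von Neumann dimensions on random totally geodesic slices.
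\end{abstract}

\maketitle

\section{Introduction}

By a Kleinian group we mean a discrete subgroup $\Ga$ of $G=\Isom(\H^n)$. In dimension $3$, finite generation has strong consequences. A finitely generated Kleinian group is finitely presented by Scott \cite{Scott} and has finitely many cusps by Sullivan \cite{Sul81}. By Thurston's hyperbolization theorem it is isomorphic to a geometrically finite group, so it is hyperbolic relative to its rank two cusp subgroups. All three statements fail in dimension $4$. Kapovich and Potyagailo \cite{KP} found finitely generated groups which are not finitely presented, Bowditch and Mess \cite{BM} found such groups inside a cocompact lattice, and Kapovich \cite{Kap95} found a finitely generated free group with infinitely many rank one cusps. More recently, Italiano, Martelli and Migliorini showed that finite presentability does not help in high dimensions. In $\H^7$ and $\H^8$ there are finitely presented groups with infinitely many full rank cusps \cite{IMM1}, and relative hyperbolicity fails already in $\H^5$ (see \cite{IMM2} and Remark \ref{rem:sharp}).

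Positive results in higher dimensions have been sought under a bound on the critical exponent $\delta=\delta(\Ga)$, which is the abscissa of convergence of the Poincar\'e series
\[P_s(x,y)=\sum_{\ga\in\Ga}e^{-sd(x,\ga y)}.\]
Kapovich \cite{Kap09} bounded the homological dimension relative to the cusps by $\delta+1$. Liu and Wang \cite{LW26} proved that finitely generated groups with $\delta<1$ are geometrically finite and virtually free (see also \cite{Hou}). In \cite{LW}, they used Eisenstein series to bound the number of full rank toric cusps in terms of $\dim H^{n-1}(\Ga,\Ad)$, which leads to the question of when this dimension is finite. They also conjectured that a finitely generated group with $\delta<r$ has finitely many cusps of rank $r$.

In this paper we show that in dimension $4$, finite presentability alone restores the three-dimensional description of the group. We only need the weaker homological condition $FP_2$. Recall that $\Ga$ is of type $FP_k$ if $\Z$ has a free $\Z\Ga$-resolution which is finitely generated in degrees $\le k$.

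\begin{theorem}\label{thm:four}
Let $\Ga<\Isom(\H^4)$ be a torsion-free discrete subgroup of type $FP_2$, for example a finitely presented one. Then
\begin{enumerate}
\item $\Ga$ has finitely many cusps of rank at least $2$;
\item $\Ga$ is hyperbolic relative to the corresponding maximal parabolic subgroups.
\end{enumerate}
\end{theorem}

The group need not be geometrically finite or lie in a lattice, and nothing is assumed about its injectivity radius. We deduce the theorem from a statement which holds in every dimension.

\begin{theorem}\label{thm:three}
Let $\Ga<\Isom(\H^n)$ be a torsion-free discrete subgroup of type $FP_2$ with $\delta(\Ga)<3$. Then both conclusions of Theorem \ref{thm:four} hold.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Ga$ be as in Theorem \ref{thm:four} or \ref{thm:three}. Then $\Ga\backslash\H^n$ is homotopy equivalent to a finite complex, so $H^*(\Ga,V)$ is finite dimensional for every finite dimensional module $V$. If $\Ga$ does not contain $\Z^2$, then it is word hyperbolic. In particular, every finitely presented subgroup of the fundamental group of a closed hyperbolic $4$-manifold is word hyperbolic.
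\end{corollary}

The closest earlier result we know is Gersten's theorem \cite{Ger} that finitely presented subgroups of hyperbolic groups of cohomological dimension $2$ are hyperbolic. Brady \cite{Bra} showed that this fails in cohomological dimension $3$, so the corollary is not a consequence of dimension alone. Finiteness properties have also been derived from the vanishing of a top $\ell^2$-Betti number by Jaikin-Zapirain and Linton \cite{JL}, using algebraic methods.

Our argument for cusp finiteness works in every degree. For each $r\ge3$, it proves the conjecture of Liu and Wang for groups of type $FP_{r-1}$, and it covers cusps of rank $r-1$ as well.

\begin{theorem}\label{thm:cusp}
Let $k\ge2$, and let $\Ga<\Isom(\H^n)$ be a torsion-free discrete subgroup of type $FP_k$ with $\delta(\Ga)<k+1$. Then $\Ga$ has finitely many cusps of rank at least $k$.
\end{theorem}

\begin{remark}\label{rem:sharp}
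Theorem \ref{thm:four} is sharp in three ways. Finite generation is not enough by \cite{KP}, and rank one cusps must be excluded by \cite{Kap95}. Moreover, it is false in $\H^5$. Indeed, the fiber group of the cusped $5$-manifold in \cite{IMM2} has a finite classifying space. Suppose it were hyperbolic relative to its cusp subgroups. By the Dehn filling theorem \cite{GM}, coning off the cusps of a sufficiently deep finite cover of the fiber would give a hyperbolic group. But these are the groups shown in \cite{IMM2} not to be hyperbolic.
\end{remark}

We now describe the proof of Theorem \ref{thm:three}. Like \cite{Sul81} and \cite{LW}, it plays many independent classes against a finite dimension. Let $N$ be a neighborhood of an orbit, and cut it by a random hyperplane $W$. The $1$-chains of $N\cap W$ form a space of finite von Neumann dimension. Each point from which a component of $N\cap W$ looks large contributes a vector to this space, and these vectors are nearly orthogonal because $\delta-1<2$. So, seen from a point far out in the thick part, most slices of $N$ have only small components. We use this to move a filling of a loop in $N$ close to the convex hull of the loop, without moving it far from $N$. The hull has linear volume, and a linear isoperimetric inequality follows.

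\subsection*{Organization of the paper}
Section \ref{sec:pre} collects facts on convex hulls, random subspaces, von Neumann dimension and hyperbolic graphs. In Section \ref{sec:thin}, we construct a thin part outside of which the Poincar\'e series is bounded. Section \ref{sec:slice} contains the estimate on slices, and Section \ref{sec:fill} turns it into a statement about fillings. Section \ref{sec:gap} bounds the critical exponent in dimension four. The main results are proved in Section \ref{sec:proof}.

\section{Preliminary}\label{sec:pre}

\subsection{Conventions}
The theorems are trivial for elementary groups. So from now on $\Ga$ is discrete, torsion-free and non-elementary, and $M=\Ga\backslash\H^n$. We fix $k\geq2$. After embedding $\H^n$ in a larger hyperbolic space, we may assume $n\ge k+2$. We write $S^{+r}$ for the open $r$-neighborhood of a set $S$, and $C,c$ for positive constants which may change from line to line.

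Distinct maximal elementary subgroups of $\Ga$ intersect trivially. Such a subgroup $\Pi$ is either cyclic or parabolic of rank at least $2$. If $\Pi$ is parabolic and fixes $\infty$ in the upper half-space $\R^{n-1}\times\R_+$, then it acts cocompactly on an affine subspace $\E_\Pi\subset\R^{n-1}$ whose dimension is its rank. A subgroup of finite index acts on $\E_\Pi$ by translations.

Fix a torsion-free cocompact lattice $\Lambda<G$ and a $\Lambda$-invariant triangulation $\T$ of $\H^n$ by geodesic simplices of diameter less than $\eta$. Here $\eta<1/100$ is a sufficiently small absolute constant. The translates $\tau=g\T$ are parametrized by the probability space $G/\Lambda$. By invariance, the expected number of $j$-simplices of $\tau$ with barycenter in a given set is a fixed multiple of the volume of the set.

\subsection{Convex hulls}
The second part of the next lemma is a coarse form of the volume bound in \cite{BE}.

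\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item There is $c_0=c_0(n)$ such that, for any $S\subset\H^n$, every point of $\Hull(S)$ is within $c_0$ of a geodesic segment with endpoints in $S$.
\item If $S$ is a path of length $\ell$, then $\vol(\Hull(S)^{+r})\le C_r(1+\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Carath\'eodory's theorem and the thinness of triangles. For (2), subdivide $S$ by points $p_0,\dots,p_m$ into $m\le\ell+1$ arcs of length at most $1$. By (1), $\Hull(S)^{+r}$ lies in the $r'$-neighborhood of $\bigcup_i[p_0,p_i]$, where $r'=r+c_0+2$. Put $h_i=\max\{0,r'+1-d(\cdot,[p_0,p_i])\}$. The function $|h_{i+1}-h_i|$ is supported within bounded distance of $[p_0,p_i]$ and is at most $C_re^{-d(\cdot,p_i)}$, so its integral is at most $C_r$. Now integrate $\max_i h_i\le h_0+\sum_i|h_{i+1}-h_i|$.
\end{proof}

\subsection{Random subspaces}
A \emph{subspace} is a complete totally geodesic submanifold. The subspaces of codimension $j$ in a hyperbolic space carry an invariant measure. We normalize it so that those meeting a given unit ball have measure $1$. Then
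\begin{equation}\label{eq:crofton}
\text{measure}\{W: d(x,W)\le r,\ d(y,W)\le r\}\le C_re^{-jd(x,y)}.
\end{equation}
Indeed, on the subspaces meeting $B(x,r)$, the measure is dominated by a multiple of the law of a uniformly random subspace $W$ through a uniformly random point $x'\in B(x,r+1)$. If $\vartheta$ is the angle between $W$ and $[x',y]$, then $\sinh d(y,W)=\sinh d(x',y)\sin\vartheta$, and $\sin\vartheta\le t$ has probability $O(t^j)$.

\begin{lemma}\label{lem:two}
Let $x,x'$ be points of a hyperbolic space $W$. Let $L,L'\subset W$ be independent random subspaces of codimension $2$ meeting the unit balls about $x$ and $x'$ respectively. For $0<\theta<2$, the expectation of $e^{-\theta d(L,L')}$ is at most $C_\theta e^{-\theta d(x,x')}$.
\end{lemma}

\begin{proof}
Let $t$ and $t'$ be the lengths of the parts of $[x,x']$ within distance $3$ of $L$ and $L'$. By convexity these are an initial and a final segment. Let $y\in L$ and $y'\in L'$. Quadrilaterals are $2$-thin, so the rest of $[x,x']$ is within $2$ of $[y,y']$. Hence $d(L,L')\ge d(x,x')-t-t'-4$. By \eqref{eq:crofton}, $t\ge u$ has probability $O(e^{-2u})$, and likewise for $t'$. The lemma follows by independence.
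\end{proof}

\subsection{Von Neumann dimension}
We use the dimension theory of measure preserving actions, as in \cite{Gab}. Let $\Ga$ preserve a $\sigma$-finite standard measure space $\Omega$. Let $(I_\omega)_{\omega\in\Omega}$ be a measurable equivariant family of countable sets, whose elements have equivariant \emph{positions} in $\H^n$. The position of a simplex is its barycenter. Fix a Borel fundamental domain $\mathcal D\subset\H^n$ for $\Ga$. For a nonnegative function $a(\omega,i)$ put
\[\int_I a=\int_\Omega\ \sum_{i\in I_\omega\text{ positioned in }\mathcal D}a(\omega,i)\,d\omega.\]
If $V_\omega\subset\ell^2(I_\omega)$ is a measurable equivariant family of closed subspaces with orthogonal projections $p_\omega$, set $\dim V=\int_I\|p_\omega e_i\|^2$. This is monotone and additive on orthogonal sums.

\begin{lemma}\label{lem:dim}
If $Z_\omega:V_\omega\to\ell^2(J_\omega)$ is a measurable equivariant family of bounded operators, then $\dim(\ker Z)^\perp\le\dim\ell^2(J)$.
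\end{lemma}

\begin{proof}
Let $U_\omega$ be the partial isometry in the polar decomposition of $Z_\omega$, extended by zero on $V_\omega^\perp$. The function $|\langle U_\omega e_i,e_j\rangle|^2$ is $\Ga$-invariant. So its total mass is the same whether we require $i$ or $j$ to be positioned in $\mathcal D$. Thus $\int_I\|Ue_i\|^2=\int_J\|U^*e_j\|^2\le\int_J1$.
\end{proof}

\subsection{Hyperbolic graphs}
The following criterion is proved for Cayley graphs in \cite[Proposition 4.1]{KK}. We need it for general graphs, so we include a proof. Its converse is the usual linear isoperimetric inequality.

\begin{lemma}\label{lem:hyp}
Let $\X$ be a connected graph and $b\geq1$ an integer. Suppose that every loop of length $\ell$ is a mod $2$ sum of at most $b\ell$ loops of length at most $b$. Then $\X$ is hyperbolic.
\end{lemma}

\begin{proof}
Let $\ga$ be a geodesic through a vertex $x$, and let $p$ be a path with the same endpoints avoiding the closed ball $B(x,r)$. Bonk \cite{Bonk} proved that a geodesic space is hyperbolic if the infimal length of such paths $p$ grows superlinearly in $r$. We show that it grows exponentially.

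For an integer $t\le r$, call a mod $2$ cycle a \emph{$t$-cycle} if it has the same edges as $\ga$ inside $B(x,t)$. Let $a(t)$ be the least number of loops of length at most $b$ whose sum is a $t$-cycle, and take a family attaining it. For $2b\le u\le t-b$, let $c_u$ be the sum of the loops of the family which meet $B(x,u)$. Let $n_u$ be the number of those which meet $B(x,u+b)$ but not $B(x,u)$.

Then $c_u$ is a $u$-cycle. It consists of a segment of $\ga$ of length $2u$ and at most $2b+bn_u$ further edges. These further edges join the endpoints of the segment, so $2u\le2b+bn_u$. Hence $n_u\ge2$, and $c_u$ has at most $4bn_u$ edges. Therefore $a(u)\le4b^2n_u$. Summing over $u=2b,3b,\dots$ gives
\[a(jb)\ge\frac1{4b^2}\sum_{i=2}^{j-1}a(ib)\qquad(jb\le r).\]
So $a$ grows exponentially, while $a(r)\le2b\cdot\mathrm{length}(p)$.
\end{proof}

\section{Construction of the thin part}\label{sec:thin}

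We will need a uniform bound on the Poincar\'e series outside the cusps and tubes. To obtain it in all dimensions, we enlarge the usual Margulis regions.

\begin{proposition}\label{prop:thin}
Let $s>\delta$. There are open sets $T_\Pi\subset\H^n$, indexed by the maximal elementary subgroups $\Pi<\Ga$ and satisfying $\ga T_\Pi=T_{\ga\Pi\ga^{-1}}$, with the following properties.
\begin{enumerate}
\item If $\Pi\ne\Pi'$, then $d(T_\Pi,T_{\Pi'})\ge1$.
\item For every $r$ there is $\epsilon>0$ such that $B(y,r)\subset T_\Pi$ whenever a nontrivial element of $\Pi$ moves $y$ by less than $\epsilon$.
\item $P_s$ is bounded on $\Thick\times\Thick$, where $\Thick=\H^n\setminus\bigcup_\Pi T_\Pi$.
\end{enumerate}
\end{proposition}

Fix $\sigma\in(\delta,s)$, and fix $\epsilon_0>0$ with $2\epsilon_0$ less than the Margulis constant. For a subgroup $\Ga'\le\Ga$, let $m_{\Ga'}(y)$ be the number of its elements moving $y$ by at most $\epsilon_0$, and put $m=m_\Ga$. Covering a ball by sets of diameter $\epsilon_0$ gives
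\begin{equation}\label{eq:pack}
\#\{\ga\in\Ga':d(w,\ga y)\le r\}\le C_r\,m_{\Ga'}(y)\qquad\text{for all }w,y.
\end{equation}
Let $(\mu_y)$ be a Patterson--Sullivan density \cite{Sul79}. These are nonzero finite measures on $\partial_\infty\H^n$ with $\ga_*\mu_y=\mu_{\ga y}$ and $\mu_{y'}\ge e^{-\delta d(y,y')}\mu_y$. Let $\phi(y)$ be the total mass of $\mu_y$. We use Sullivan's shadow argument in the following form.

\begin{lemma}\label{lem:shadow}
Let $S\subset\Ga'$, $U\subset\partial_\infty\H^n$ and $\theta>0$. Suppose that $0<d(y,\ga y')\le R$ and $\angle_y(\ga y',\xi)\ge\theta$ for all $\ga\in S$ and $\xi\in U$. Then
\[|S|\,\mu_y(U)\le C_\theta\, m_{\Ga'}(y)\,\phi(y')\,e^{\sigma R}.\]
\end{lemma}

\begin{proof}
For $\ga\in S$ we have $\mu_{y'}(\ga^{-1}U)\ge e^{-\delta R}\mu_y(U)$. If $\xi\in\ga^{-1}U$, then $\ga^{-1}y$ is within a distance depending only on $\theta$ of the initial segment of length $R$ of $[y',\xi)$. By \eqref{eq:pack}, each $\xi$ lies in at most $C_\theta(1+R)m_{\Ga'}(y)$ of the sets $\ga^{-1}U$. Now sum over $S$.
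\end{proof}

\begin{lemma}\label{lem:apart}
Let $\Pi\ne\Pi'$ be maximal elementary subgroups with $m_\Pi(y)>1$ and $m_{\Pi'}(y')>1$. Then $m(y)m(y')\le Ce^{2\sigma d(y,y')}$.
\end{lemma}

\begin{proof}
Let $S$ and $S'$ be the sets counted by $m(y)$ and $m(y')$. By the Margulis lemma, $S\subset\Pi$ and $S'\subset\Pi'$. Let $y_1$ be the first point of $[y,y']$ which some $\ga\in S$ moves by exactly $2\epsilon_0$. Define $y_1'$ in the same way from the other end. The Margulis lemma shows that these points exist, that $[y,y_1]$ and $[y_1',y']$ are disjoint, and that $m_{\Pi'}(y_1)=m_\Pi(y_1')=1$.

In the hyperboloid model, parametrize the line from $y$ to $y'$ as $y(t)=(e^t\zeta+e^{-t}\zeta')/2$, where $\zeta,\zeta'$ are null vectors and $y(0)=y_1$. Then
\[\cosh d(y(t),\ga y(t))=ae^{2t}+b+a'e^{-2t},\qquad a=-\tfrac14\langle\zeta,\ga\zeta\rangle\ge0,\quad a'\ge0.\]
Comparing the values at $y_1$ and $y$ gives $a\ge\cosh2\epsilon_0-\cosh\epsilon_0$. The isometries which satisfy this inequality and move $y_1$ by $2\epsilon_0$ form a compact set, and none of them fixes the ideal point $\zeta$. So there is a uniform $\theta>0$ such that $\ga$ maps the cap of angular radius $2\theta$ about $\zeta$, as seen from $y_1$, into its complement $U$. It follows that $\mu_{y_1}(U)\ge c\,\phi(y_1)$.

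If $d(y_1,y_1')$ exceeds a constant depending on $\theta$, then $S'y_1'$ is seen from $y_1$ within angle $\theta$ of $\zeta$. Lemma \ref{lem:shadow} with $\Ga'=\Pi'$ gives
\[|S'|\,\phi(y_1)\le C\phi(y_1')e^{\sigma d(y_1,y_1')}.\]
We multiply this by the symmetric inequality to conclude. If $d(y_1,y_1')$ is at most that constant, then $|S|$ and $|S'|$ are bounded by \eqref{eq:pack}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
For a large constant $A\geq1$, put
\[T_\Pi=\{x: m_\Pi(y)>Ae^{2\sigma d(x,y)}\text{ for some }y\}.\]
By Lemma \ref{lem:apart}, points $x\in T_\Pi$ and $x'\in T_{\Pi'}$ satisfy $Ce^{2\sigma d(x,x')}\ge A^2$. This gives (1). An element moving $y$ by less than $\epsilon$ has at least $\epsilon_0/\epsilon$ powers moving $y$ by at most $\epsilon_0$. This gives (2).

For (3), let $\nu(y,y',R)=\#\{\ga:d(y,\ga y')\le R\}$. Fix $\ell>1$ with $\sigma\ell/(\ell-1)<s$. We claim that for any $y,y'$ and $R\ge0$, we can move one of the two points by distance $\ell$ so that the new pair $(y_1,y_1')$ satisfies
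\begin{equation}\label{eq:step}
\nu(y,y',R)\le C\sqrt{m(y)m(y')}\,e^{\sigma R}+\nu(y_1,y_1',R-\ell+1).
\end{equation}
By symmetry we may assume $m(y)\phi(y')/\phi(y)\le\sqrt{m(y)m(y')}$. Choose $\theta$ so that two segments of length $\ell$ from one point, making an angle at most $2\theta$, end within distance $1$ of each other. Seen from $y$, some cap $U$ of angular radius $\theta$ has $\mu_y(U)\ge c\,\phi(y)$. Let $\zeta$ be its center, let $y_1\in[y,\zeta)$ be at distance $\ell$ from $y$, and let $y_1'=y'$.

The first term of \eqref{eq:step} bounds the number of points $\ga y'$ within $\ell$ of $y$, by \eqref{eq:pack}. It also bounds the number of those at angle at least $2\theta$ from $\zeta$, by Lemma \ref{lem:shadow}. All the remaining ones satisfy $d(y_1,\ga y')\le R-\ell+1$. This proves the claim.

If $x\in\Thick$, then $m(y)\le Ae^{2\sigma d(x,y)}$ for all $y$. Start with $x,x'\in\Thick$ and iterate \eqref{eq:step} until the radius is negative. We get
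\[\nu(x,x',R)\le CA\sum_{0\le j\le R/(\ell-1)}e^{\sigma j\ell}e^{\sigma(R-j(\ell-1))}\le C'e^{\sigma R\ell/(\ell-1)},\]
and (3) follows.
\end{proof}

\section{Random slices}\label{sec:slice}

A \emph{flag} is a pair $(L,W)$, where $W\subset\H^n$ is a subspace of codimension $k-1$ and $L$ is a subspace of codimension $2$ in $W$. The main case is $n=4$, $k=2$, where a flag is a line in a hyperplane.

Let $N\subset\H^n$ be open. We call a flag \emph{bad} if $L$ meets the convex hull of some path in $N\cap W$. This is an open condition. Let $\mathcal F(x)$ be the compact set of flags with $d(x,W)\le1$ and $d(x_W,L)\le1$, where $x_W$ is the projection of $x$ to $W$. Choosing first $W$ and then $L$ by the normalized invariant measures makes $\mathcal F(x)$ a probability space. Its measure is the restriction of a $G$-invariant measure on flags. We define
\[\beta(x)=\text{the probability that a flag in }\mathcal F(x)\text{ is bad}.\]
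The goal of this section is the following estimate.

\begin{theorem}\label{thm:slice}
Let $N$ be $\Ga$-invariant, and let $\max\{\delta,k\}<s<k+1$. For any points $x_1,\dots,x_q\in\H^n$,
\[\Big(\sum_i\beta(x_i)\Big)^2\le C\vol(\Ga\backslash N^{+3})\sum_{i,j}P_s(x_i,x_j),\]
where $C$ depends only on $n$, $k$, $s$ and $\T$.
\end{theorem}

We test chains against functions with exponentially decaying gradient, as is done in $\ell^p$-cohomology \cite{BP}. Let $v$ be a unit tangent vector at $y$. For $w\in\H^n$, let $r(w)$ be the distance from $w$ to the geodesic determined by $v$, and let $t(w)$ be the signed distance from $y$ to its projection. Then $\cosh d(y,w)=\cosh r\cosh t$ and $|\nabla t|=1/\cosh r$. The level sets $H_t(v)$ of $t$ are hyperplanes. Let $f_v$ be $t$ truncated to $[-1,1]$. We have $|\nabla f_v|\le Ce^{-d(y,\cdot)}$, and therefore
\begin{equation}\label{eq:osc}
|f_v(a)-f_v(b)|\le Ce^{-d(y,[a,b])}.
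\end{equation}

\begin{lemma}\label{lem:chain}
Let $v$ be a unit vector at $y$, and let $p$ be a path meeting $H_t(v)$ for all $|t|\le1$. In any translate $\tau$ of $\T$, there is a finite real $1$-chain $z$ supported in $p^{+1}$ such that $\langle z,df_v\rangle\ge1/2$ and
\[|\langle z,df_{v'}\rangle|\le C(1+d(y,y'))\,e^{-d(y,y')}\]
for every unit vector $v'$ at any point $y'$.
\end{lemma}

\begin{proof}
Let $q_t$ be a vertex of $\tau$ nearest to the first point of $p$ on $H_t=H_t(v)$. There are finitely many such vertices, and they are connected by edge paths in $p^{+1}$. So there is a chain $z$ in $p^{+1}$ with
\[\partial z=\int_0^1([q_t]-[q_{-t}])\,dt.\]
Then $\langle z,df_v\rangle\ge\int_0^1(2t-2\eta)\,dt\ge1/2$.

The segment $[y,q_t]$ is within $1$ of $H_t$. So \eqref{eq:osc} gives $|f_{v'}(q_t)-f_{v'}(y)|\le Ce^{-d(y',H_t)}$. Put $r'=r(y')$, $t'=t(y')$ and $d=d(y,y')$. Then
\[\sinh d(y',H_t)=\cosh r'\,\sinh|t-t'|\ge\cosh d\;|\tanh t-\tanh t'|.\]
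Hence
\[|\langle z,df_{v'}\rangle|\le C\int_{-1}^1\min\Big\{1,\frac{e^{-d}}{|\tanh t-\tanh t'|}\Big\}\,dt\le C(1+d)e^{-d}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
For $\alpha=(\ga,i)\in\Ga\times\{1,\dots,q\}$, let $x_\alpha=\ga x_i$ be the position of $\alpha$. Let $\Omega$ be the space of triples $\omega=(W,\tau,(L_\alpha)_\alpha)$ with the following measure. The subspace $W$ and the triangulation $\tau$ have the product of their invariant measures. Given these, the $L_\alpha\subset W$ are independent random subspaces of codimension $2$, with $L_\alpha$ meeting the unit ball about $(x_\alpha)_W$. The natural action of $\Ga$ preserves this measure. Call $\alpha$ \emph{bad} if $d(x_\alpha,W)\le1$ and $(L_\alpha,W)$ is bad. This event has measure $\beta(x_\alpha)$.

Let $E_\omega$ be the set of edges of $\tau$ with midpoint in $N^{+3}\cap W^{+1}$, oriented equivariantly. By Fubini's theorem,
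\begin{equation}\label{eq:edges}
\dim\ell^2(E)=C\vol(\Ga\backslash N^{+3}).
\end{equation}

Let $\alpha$ be bad. By Lemma \ref{lem:hull}(1), there is a path in $N\cap W$ whose endpoints $a,b$ span a segment containing a point $y_\alpha$ with $d(y_\alpha,L_\alpha)\le c_0$. Take a line in $W$ containing $[a,b]$, and let $v_\alpha$ be a unit vector tangent to it at $y_\alpha$. Prolong the path at each end by a unit segment of this line. Lemma \ref{lem:chain} then gives a chain $z_\alpha$ supported on $E_\omega$. We make these choices measurably for the indices $(1,i)$, by the measurable selection theorem, and extend them equivariantly. Write $f_\alpha=f_{v_\alpha}$.

Fix $R>0$. Let $I_\omega$ be the set of bad $\alpha$ such that $\|z_\alpha\|_2\le R$ and both $y_\alpha$ and the support of $z_\alpha$ lie in $B(x_\alpha,R)$. As $R\to\infty$, we have $\int_I1\to\sum_i\beta(x_i)$. The balls $B(x_\alpha,R)$ have bounded overlap, so
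\[Z:\ell^2(I_\omega)\to\ell^2(E_\omega),\qquad Ze_\alpha=z_\alpha,\]
is a bounded operator. Let $p$ be the projection onto $(\ker Z)^\perp$. Lemma \ref{lem:dim} gives
\begin{equation}\label{eq:rank}
\int_I\|pe_\alpha\|^2\le\dim\ell^2(E).
\end{equation}

For $\alpha\in I_\omega$, define a function $A_\alpha$ on $I_\omega$ by $A_\alpha(\alpha')=\langle z_{\alpha'},df_\alpha\rangle$. The restriction of $df_\alpha$ to the union of the supports of the $z_{\alpha'}$ has squared norm at most
\[C_R\sum_{\alpha':\,d(x_{\alpha'},W)\le1}e^{-2d(x_\alpha,x_{\alpha'})}.\]
By \eqref{eq:crofton}, the integral of this over all $W$ within $1$ of $x_\alpha$ is at most $C_R\sum_jP_{k+1}(x_\alpha,x_j)<\infty$. So almost everywhere this restriction is square summable, and $A_\alpha$ is its image under $Z^*$. In particular $pA_\alpha=A_\alpha$. By Lemma \ref{lem:chain} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
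\frac12\int_I1\le\int_I\langle A_\alpha,pe_\alpha\rangle\le\Big(\int_I\|pe_\alpha\|^2\Big)^{1/2}\Big(\int_I\|A_\alpha\|^2\Big)^{1/2}.
\end{equation}

It remains to bound the last factor independently of $R$. Put $\theta=s-k+1\in(1,2)$. Lemma \ref{lem:chain} gives
\[|A_\alpha(\alpha')|^2\le Ce^{-\theta d(y_\alpha,y_{\alpha'})}\le Ce^{-\theta d(L_\alpha,L_{\alpha'})}.\]
Fix $W$ within $1$ of both $x_\alpha$ and $x_{\alpha'}$. The expectation of the right side is at most $Ce^{-\theta d(x_\alpha,x_{\alpha'})}$. This is Lemma \ref{lem:two} if $\alpha\ne\alpha'$, and is trivial otherwise. By \eqref{eq:crofton}, the set of such $W$ has measure at most $Ce^{-(k-1)d(x_\alpha,x_{\alpha'})}$. Hence
\[\int_I\|A_\alpha\|^2\le C\sum_{i,j}P_s(x_i,x_j).\]
Combine this with \eqref{eq:edges}, \eqref{eq:rank} and \eqref{eq:CS}, and let $R\to\infty$.
\end{proof}

When $\delta<k+1$, we fix $s_0$ with $\max\{\delta,k\}<s_0<k+1$. The sets $T_\Pi$ and $\Thick$ will be those given by Proposition \ref{prop:thin} for $s_0$.

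\begin{corollary}\label{cor:bounded}
Suppose $\delta<k+1$, and let $N$ be a $\Ga$-invariant open set with $\vol(\Ga\backslash N^{+3})<\infty$. For every $\epsilon>0$, the set $\Thick\cap(N^{+1}\cup\{\beta>\epsilon\})$ has bounded image in $M$.
\end{corollary}

\begin{proof}
The injectivity radius is bounded below on $\Thick$, so the volume bound takes care of $\Thick\cap N^{+1}$. Choose $s\in(s_0,k+1)$. For $x,x'\in\Thick$ we have $P_s(x,x')\le Ce^{-(s-s_0)d(x,\Ga x')}$. Suppose that $\Thick\cap\{\beta>\epsilon\}$ has unbounded image. Then for every $q$ it contains $q$ points so far apart in $M$ that $\sum_{i\ne j}P_s(x_i,x_j)\le1$. Theorem \ref{thm:slice} gives $(q\epsilon)^2\le Cq$, which is false for large $q$.
\end{proof}

\section{Construction of fillings}\label{sec:fill}

In this section $N\subset\H^n$ is any open set, and chains have coefficients in $\Z/2$. Simplicial chains are taken in $\T$, and they are finite unless we say otherwise. The random perturbation in the following proof is in the spirit of the Federer--Fleming deformation theorem.

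\begin{theorem}\label{thm:fill}
There is $\epsilon_1>0$, depending only on $n$, $k$ and $\T$, such that the set
\[\widehat N=N^{+1}\cup\{\beta>\epsilon_1\}\]
has the following property. Let $D$ be a simplicial $k$-chain in $N$, and let $Q$ be a nonempty convex set containing $\partial D$. Then $\partial D=\partial\Sigma$ for a simplicial chain $\Sigma$ all of whose vertices lie in $\widehat N\cap Q^{+4}$.
\end{theorem}

\begin{proof}
Since $Q$ is contractible, $\partial D=\partial A$ for a simplicial chain $A$ in $Q^{+1}$. Put $z=D+A$. Let $F'$ be the full subcomplex of $\T$ on the vertices in $\widehat N\cup Q^{+3}$, and let $F$ be the full subcomplex on the other vertices.

It suffices to show that $z=\partial B$ for a chain $B$ in $F'$. Indeed, write $B=B_1+B_2$, where $B_1$ consists of the simplices having a vertex in $Q^{+3}$. All vertices of $B_2$ lie in $\widehat N$, so
\[\Sigma=D+\partial B_2=A+\partial B_1\]
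is as required.

The complex $F'$ is a deformation retract of $\H^n\setminus F$. Put $d=n-k-1$. By Alexander duality, $H_k(\H^n\setminus F)\cong H^d_c(F)$, and the dual of this vector space is the locally finite homology of $F$ in degree $d$. So we must show that $z$ has zero linking number with each locally finite simplicial $d$-cycle $Y$ in $F$. We do this by building a random chain bounded by $Y$.

\smallskip
\emph{The random chain.} Fix $o\in Q$ and use the hyperboloid model in $\R^{n,1}$. For a vertex $v$ of $Y$, let $u_v$ be the unit tangent vector at $v$ pointing away from $o$. Let $|\cdot|_v$ be the Euclidean norm on $\R^{n,1}=\R v\oplus T_v\H^n$ in which $v$ is a unit vector orthogonal to $T_v\H^n$. Choose vectors $v^0$ and $v^1$ uniformly in the $|\cdot|_v$-balls of radius $\eta$ about $v$ and $v+2u_v$. All these choices are independent. Since $d(o,v)\ge3$, any vertex $w$ of $Y$ equal or adjacent to $v$ satisfies
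\begin{equation}\label{eq:near}
|w^0-v|_v=O(\eta),\qquad|w^1-(v+2u_v)|_v=O(\eta),
\end{equation}
with absolute constants.

Order the vertices of $Y$. For each simplex $[v_0<\dots<v_d]$ of $Y$ and each $0\le j\le d$, intersect $\H^n$ with the convex cone generated by
\[v_0^0,\dots,v_j^0,\,v_j^1,\dots,v_d^1.\]
We call the result $\Delta$ a \emph{piece} based at $v_0$. Almost surely it is a convex polyhedron of codimension $k$. The vector $v+2u_v$ is spacelike. So by \eqref{eq:near}, a face generated only by vectors $v_i^1$ does not meet $\H^n$.

Also by \eqref{eq:near}, a piece based at $v$ lies in the half-space $H_v\ni v$ whose boundary crosses $[o,v]$ perpendicularly at distance $1$ from $v$. Hence the pieces form a locally finite family. Every segment from $o$ to $H_v$ passes within $2$ of $v$. Since $Q^{+1}$ is convex and $d(v,Q)\ge3$, the pieces are disjoint from $Q^{+1}$.

By the usual prism formula, the boundary of the sum of all pieces is the cycle obtained from $Y$ by moving each vertex $v$ to the point of $\H^n$ on the ray through $v^0$. This motion has size $O(\eta)$ and does not cross $z$. So the linking number of $z$ and $Y$ is the sum of the intersection numbers $D\cdot\Delta$. Only the pieces based in a fixed large ball about $o$ can contribute, and we consider only these.

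\smallskip
\emph{Avoiding bad flags.} For each piece $\Delta$, based at $v$, choose one more independent vector uniformly in the $|\cdot|_v$-ball of radius $\eta$ about $v$. Together with $\Delta$ it spans a subspace $W_\Delta$ of codimension $k-1$. A facet of $\Delta$ spans a subspace $L$ passing within $O(\eta)$ of $v$, because one of its generators has the form $w^0$. Thus $(L,W_\Delta)\in\mathcal F(v)$.

The $d+3$ vectors defining this flag are independent, and have bounded densities on the ball $|\cdot|_v\le4$. So the law of the flag is at most a constant times the rotation invariant measure on linear flags in $(\R^{n,1},|\cdot|_v)$. On the compact set $\mathcal F(v)$ the latter is comparable to the $G$-invariant measure, with constants independent of $v$. Therefore $(L,W_\Delta)$ is bad with probability at most $C\beta(v)\le C\epsilon_1$.

Each of these finitely many events shares random vectors with at most $b$ others, where $b$ depends only on $\T$. The Lov\'asz local lemma \cite{AS} states that such events can all be avoided with positive probability if each has probability at most $1/(e(b+1))$. We choose $\epsilon_1$ so that this holds. Then we fix an outcome in which none of the flags $(L,W_\Delta)$ is bad, and in which all $W_\Delta$ and $\Delta$ are in general position with respect to $D$.

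\smallskip
\emph{The intersection numbers.} Fix $\Delta$ and put $W=W_\Delta$. The $1$-chain $D\cap W$ lies in $N\cap W$, and its boundary lies in $Q$. So it is a sum of polygonal paths $p$ in $N\cap W$, each of which is closed or has both endpoints in $Q$. In the second case, close $p$ by a geodesic segment. This segment lies in $Q$, so it misses $\Delta$.

The resulting loop bounds a $2$-chain in $\Hull(p)\subset W$. None of the flags $(L,W)$ is bad, so $\Hull(p)$ is disjoint from $\partial\Delta$. Hence $p$ crosses the hypersurface $\Delta\subset W$ an even number of times. Summing over $p$ gives $D\cdot\Delta=0$.
\end{proof}

\section{The critical exponent in dimension four}\label{sec:gap}

Bowen \cite{Bow} showed that $\ell^2$-Betti numbers can prevent hyperbolic $4$-manifolds from having small Cheeger constant. We need the following version of this principle. Its proof uses the dimension count for F\o lner sets which goes back to Cheeger and Gromov \cite{CG}.

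\begin{proposition}\label{prop:gap}
If $n=4$, $\Ga$ is of type $FP_2$ and $\vol(M)=\infty$, then $\delta<3$.
\end{proposition}

For $A\subset M$, let $\partial_1A$ be the set of points whose open unit ball meets both $A$ and its complement.

\begin{lemma}\label{lem:folner}
If $n=4$ and $\Ga$ is of type $FP_2$, then every bounded open set $A\subset M$ satisfies $\vol(A)\le C(1+\vol(\partial_1A))$.
\end{lemma}

\begin{proof}
Take $\Omega=G/\Lambda$. Let $I_\tau$ be the set of triangles of $\tau$ positioned over $A$. Let $\mathcal H_\tau$ be the space of harmonic $\ell^2$ $2$-chains of $\tau$, that is, the cycles orthogonal to the boundary of each tetrahedron. Let $V_\tau\subset\ell^2(I_\tau)$ be the closure of the space of restrictions of elements of $\mathcal H_\tau$. The projection onto $V_\tau$ dominates the compression to $\ell^2(I_\tau)$ of the projection onto $\mathcal H_\tau$. Therefore $\dim V\ge b\vol(A)$, where
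\[b=b_2^{(2)}(\Lambda)/\vol(\Lambda\backslash\H^4).\]
This number is positive \cite{Dod}.

Let $V^0_\tau\subset V_\tau$ consist of the chains vanishing on the triangles positioned over $\partial_1A$. By Lemma \ref{lem:dim},
\[\dim V^0\ge b\vol(A)-C\vol(\partial_1A).\]
Each equation defining $\mathcal H_\tau$ involves the triangles around one edge or in one tetrahedron. If these all belong to $I_\tau$, the equation holds on $V_\tau$. Otherwise elements of $V^0_\tau$, extended by zero, vanish on all of them. Thus $V^0_\tau\subset\mathcal H_\tau$.

Let $\mathsf F_*$ be a free $\Z\Ga$-resolution of $\Z$ which is finitely generated in degrees $\le2$, and let $Y_\tau$ be the union of the triangles in $I_\tau$. Both $\mathsf F_*$ and $C_*(\tau)$ are acyclic. So by induction on the degree, up to degree $2$, we get measurable equivariant chain maps $\varphi:C_*(Y_\tau)\to\mathsf F_*$ and $\psi:\mathsf F_*\to C_*(\tau)$, and a homotopy $h$ from $\psi\varphi$ to the inclusion. Since $Y_\tau$ lies in a fixed neighborhood of an orbit, these maps can be chosen with bounded coefficients and to move supports a bounded distance. So they extend to $\ell^2$-chains.

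If $u\in V_\tau^0$ and $\varphi u=0$, then $u=\partial hu$. As $u$ is harmonic, $u=0$. Lemma \ref{lem:dim} now shows that $\dim V^0$ is at most the rank of $\mathsf F_2$, which does not depend on $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
Suppose $\delta=3$. The bottom of the spectrum of $M$ is $\delta(3-\delta)$ when $\delta\ge3/2$ \cite{Sul87}, so it vanishes. Squaring test functions, we get smooth compactly supported $w\ge0$ with $\|\nabla w\|_1/\|w\|_1$ arbitrarily small. Let $\bar w$ be the average of $w$ over unit balls of $\H^4$. Then $\|\bar w\|_1=\|w\|_1$. By the Poincar\'e inequality in $\H^4$, the oscillation of $\bar w$ on $B(x,1)$ is at most $C\int_{B(x,2)}|\nabla w|$. Integrating over $x\in M$ gives
\[\int_0^\infty\vol(\partial_1\{\bar w>t\})\,dt\le C\|\nabla w\|_1.\]
So there are nonempty bounded open sets $A_i$ with $\vol(\partial_1A_i)/\vol(A_i)\to0$. By Lemma \ref{lem:folner} their volumes are bounded, and thus $\vol(\partial_1A_i)\to0$.

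The unit ball about a point of the topological boundary of $A_i$ lies in $\partial_1A_i$. So for fixed small $\epsilon$ and large $i$, this boundary misses the usual $\epsilon$-thick part of $M$. That thick part is connected, since each tube or cusp has connected boundary. It is noncompact, since $\vol(M)=\infty$. As $A_i$ is bounded, it lies in the $\epsilon$-thin part.

For small $\epsilon$, the set $A_i^{+1}$ is then contained in the Margulis tubes and cusps. The group of each tube or cusp fixes a point at infinity. The unit vector field pointing away from this point descends to the tube or cusp, and has divergence $3$. Its time $1/2$ flow embeds $A_i$ in $A_i\cup\partial_1A_i$ and multiplies volume by $e^{3/2}$. Hence $\vol(\partial_1A_i)\ge\vol(A_i)$, a contradiction.
\end{proof}

\section{Cusps and relative hyperbolicity}\label{sec:proof}

We can now prove the main results. Chains again have coefficients in $\Z/2$, and $o\in\H^n$ is a base point.

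\subsection*{Proof of Theorem \ref{thm:cusp}}
Let $\mathsf F_*$ be a free $(\Z/2)\Ga$-resolution of $\Z/2$ which is finitely generated in degrees $\le k$. Map it equivariantly to the augmented singular chain complex of $\H^n$. Choose a bounded-radius neighborhood $N$ of $\Ga o$ which contains the $1$-neighborhood of the images in degrees $\le k$. By Corollary \ref{cor:bounded}, the set
\[K=N\cup(\widehat N\cap\Thick)\]
has bounded image in $M$. By Proposition \ref{prop:thin}(1), only finitely many conjugacy classes of $\Pi$ satisfy $d(T_\Pi,K)<1$. So it suffices to derive a contradiction from a maximal parabolic subgroup $\Pi$ of rank at least $k$ with $d(T_\Pi,K)\ge1$.

Let $\Pi$ fix $\infty$. It contains a subgroup $\Pi_0\cong\Z^k$ acting cocompactly by translations on a $k$-plane $\E\subset\R^{n-1}$, and we may assume $0\in\E$. Give $\E\times\{1\}$ a $\Pi_0$-invariant cubical structure. Its chain complex maps $\Pi_0$-equivariantly to $\mathsf F_*$, and hence to singular chains in $N$. The composition is equivariantly chain homotopic in $\H^n$ to the inclusion.

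Apply this to a large cube $J\subset\E\times\{1\}$ centered over $0$, and take a simplicial approximation. We get a simplicial $k$-chain $D$ in $N$ such that $\partial D$ is homologous to $\partial J$ within $(\partial J)^{+C}$, where $C$ is independent of $J$. Put $Q=\Hull(\partial D)$, and let $\Sigma$ be given by Theorem \ref{thm:fill}.

Since $d(T_\Pi,K)\ge1$, a simplex of $\Sigma$ with one vertex in $T_\Pi$ has all its vertices there. These simplices share no face with the other simplices of $\Sigma$ or with $\partial D$, so their sum is a cycle. We delete them. Now no vertex of $\Sigma$ lies in $T_\Pi$.

Let $\pi:\R^{n-1}\times\R_+\to\E$ be the Euclidean orthogonal projection. For large $J$, the cycle $\pi(\partial D)$ is nontrivial in $H_{k-1}(\E\setminus\{0\})$. So $\Sigma$ contains a point $w$ with $\pi(w)=0$. Choose $(x,h)\in Q$ within distance $4$ of $w$, so that $|\pi(x)|\le h\sinh4$. Let $r$ be the Euclidean distance from $0$ to $\pi(\partial J)$. For large $r$, the set
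\[\{(x,h):\operatorname{dist}(x,\E)\le C,\ |x|^2+h^2\ge r^2/4\}\]
contains $\partial D$. It is hyperbolically convex, so it contains $Q$. It follows that $h\to\infty$ as $r\to\infty$.

Then $(\pi(x),h)$ is within $5$ of $w$, and a fixed nontrivial element of $\Pi_0$ moves it by $O(1/h)$. By Proposition \ref{prop:thin}(2), a simplex of $\Sigma$ containing $w$ lies in $T_\Pi$ once $r$ is large. This is a contradiction.\qed

\subsection*{Proof of Theorem \ref{thm:three}}
Take $k=2$. By Theorem \ref{thm:cusp}, there is a finite set $\mathcal P$ of representatives for the conjugacy classes of maximal parabolic subgroups of rank at least $2$. Choose a finite generating set of $\Ga$ which contains generators of each $\Pi\in\mathcal P$.

Let $\X$ be the cusped graph of Groves and Manning. It is obtained from the Cayley graph by attaching a horoball to each coset $g\Pi$ with $\Pi\in\mathcal P$. The horoball has vertices $(a,l)$, where $a\in g\Pi$ and the level $l\ge0$ is an integer, and $(a,0)$ is identified with $a$. Edges join $(a,l)$ to $(a,l+1)$, and $(a,l)$ to $(a',l)$ if $a^{-1}a'$ has word length between $1$ and $2^l$ in $\Pi$. The horoballs are hyperbolic, and $\Ga$ is hyperbolic relative to $\mathcal P$ if and only if $\X$ is hyperbolic \cite[Theorems 3.8 and 3.25]{GM}. We will check the hypothesis of Lemma \ref{lem:hyp}.

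\smallskip
\emph{From $\X$ to $\H^n$.} For $\Pi\in\mathcal P$, use an upper half-space in which $\Pi$ fixes $\infty$. Pick $e\in\E_\Pi$ and put $o_{\Pi,l}=(e,2^l)$. Define an equivariant map $f$ on the vertices of $\X$ by $f(a)=ao$, and by $f(a,l)=a\,o_{\Pi,l}$ for $l\ge1$. Adjacent vertices have images at bounded distance. Conversely, since $\Pi$ acts properly and cocompactly on $\E_\Pi$, two vertices of a horoball whose images are at bounded distance are at bounded distance in that horoball.

At least $c2^l$ elements of $\Pi$ move $o_{\Pi,l}$ by at most $1$. So the image of $B(o_{\Pi,l},r)$ in $M$ has volume at most $C_r2^{-l}$, and $\Ga\backslash f(\X)^{+r}$ has finite volume for every $r$. As $l\to\infty$, this ball leaves every bounded subset of $M$, and it eventually lies in $T_\Pi$. So if two vertices have images at bounded distance, they either both have bounded level or lie in the same horoball. In both cases they are at bounded distance in $\X$.

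Send each vertex $a$ of $\X$ to a vertex of $\T$ nearest to $f(a)$, and each edge to an edge path of bounded length. Write $\bar c$ for the image of a loop $c$. Since $\Ga$ is of type $FP_2$ and the horoballs are hyperbolic, every loop in $\X$ is a sum of loops of uniformly bounded length. Hence there is $r_0$ such that every $\bar c$ lies in $N=f(\X)^{+r_0}$ and bounds a simplicial chain there. By Corollary \ref{cor:bounded}, we can choose $r_1\geq r_0$ so that
\[U=f(\X)^{+r_1}\supset(\widehat N\cap\Thick)^{+1}.\]

\smallskip
\emph{From $U$ back to $\X$.} If $T_\Pi$ comes within $r_1$ of the image of a vertex of large level, then $\Pi$ is the stabilizer of the horoball of that vertex. The other vertices form finitely many orbits, and any ball meets only finitely many sets $T_\Pi$. So the groups $\Pi$ with $T_\Pi\cap U\ne\emptyset$ form finitely many conjugacy classes.

For each such $\Pi$ we choose a subgraph $\X_\Pi\subset\X$, equivariantly. If $\Pi$ is parabolic of rank at least $2$, we take its horoball. Otherwise $\Pi$ is cyclic, and we take a connected subgraph on which it acts cocompactly. The graphs $\X_\Pi$ are uniformly hyperbolic in their own path metrics. The preceding paragraph also shows that $T_\Pi\cap U$ lies within a uniformly bounded distance of $f(\X_\Pi)$.

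So we can assign to each vertex $v$ of $\T$ in $U$ a vertex $\rho(v)$ of $\X$, with $d(v,f\rho(v))$ bounded, such that $\rho(v)\in\X_\Pi$ if $v\in T_\Pi$. We extend $\rho$ to the edges between these vertices by paths of bounded length, chosen in $\X_\Pi$ if both endpoints are in $T_\Pi$.

\smallskip
\emph{The isoperimetric inequality.} Let $c$ be a loop of length $\ell\ge1$ in $\X$. By Theorem \ref{thm:fill}, $\bar c=\partial\Sigma$ for a $2$-chain $\Sigma$ with vertices in $\widehat N\cap\Hull(\bar c)^{+4}$. By Lemma \ref{lem:hull}(2), the number $|\Sigma|$ of its triangles is at most $C\ell$. Write
\[\Sigma=\Sigma_0+\sum_\Pi\Sigma_\Pi,\]
where $\Sigma_\Pi$ consists of the triangles with all vertices in $T_\Pi$. Each triangle of $\Sigma_0$ has a vertex in $\widehat N\cap\Thick$, so it lies in $U$. The cycles $\partial\Sigma_\Pi$ are disjoint and their sum is $\bar c+\partial\Sigma_0$, so they also lie in $U$. Thus, as mod $2$ cycles in $\X$,
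\[c=(c+\rho\bar c)+\rho(\partial\Sigma_0)+\sum_\Pi\rho(\partial\Sigma_\Pi).\]
The first term is a sum of $\ell$ loops of bounded length, and the second is a sum of $|\Sigma_0|$ such loops. The cycle $\rho(\partial\Sigma_\Pi)$ has at most $C|\Sigma_\Pi|$ edges and lies in the hyperbolic graph $\X_\Pi$. So it is a sum of at most $C|\Sigma_\Pi|$ loops of bounded length. In total we have used at most $C\ell$ loops, and $\X$ is hyperbolic by Lemma \ref{lem:hyp}.\qed

\subsection*{Proof of Theorem \ref{thm:four}}
The statement is classical for lattices \cite{Farb}. If $\vol(M)=\infty$, then $\delta<3$ by Proposition \ref{prop:gap}, and Theorem \ref{thm:three} applies.\qed

\subsection*{Proof of Corollary \ref{cor:main}}
A torsion-free relatively hyperbolic group has a finite classifying space if its peripheral subgroups do \cite{Dah}. Here they are fundamental groups of closed flat manifolds, and $M$ is aspherical. This proves the first statement. If $\Ga$ does not contain $\Z^2$, there are no peripheral subgroups and $\Ga$ is hyperbolic. This applies to subgroups of cocompact lattices.\qed

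\section{Further discussions}

\subsection*{Geometrically infinite groups}
Our conclusions concern the abstract group, and they cannot be improved to geometric finiteness. The fiber group of a closed fibered hyperbolic $3$-manifold satisfies the hypotheses of Theorems \ref{thm:four} and \ref{thm:three}, and it is geometrically infinite. Its orbits are exponentially distorted, but its loops still bound near their convex hulls.

\subsection*{Finitely generated groups}
Sections \ref{sec:thin}--\ref{sec:fill} use no finiteness property of $\Ga$. The condition $FP_k$ enters Theorem \ref{thm:cusp} only to provide one neighborhood $N$ in which the cycles coming from all the cusps bound. Without it our method says nothing, and we make no claim about the conjecture of \cite{LW} for groups which are only finitely generated.

\subsection*{Larger critical exponents}
The dimension in Theorem \ref{thm:four} is optimal, but we do not know the optimal constant in Theorem \ref{thm:three}. The example in Remark \ref{rem:sharp} acts on $\H^5$, so this constant lies between $3$ and $4$. When $\delta>3$, a typical subspace of codimension $3$ may meet $N$, and the construction of Section \ref{sec:fill} breaks down.

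\begin{question}
Is every finitely presented Kleinian group with $\delta<4$ hyperbolic relative to its cusp subgroups of rank at least $2$?
\end{question}

\begin{thebibliography}{IMM24}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, Wiley, Chapter 5.

\bibitem[BE12]{BE} I. Benjamini and R. Eldan, \emph{Convex hulls in the hyperbolic space}, Geom. Dedicata 160 (2012).

\bibitem[Bon96]{Bonk} M. Bonk, \emph{Quasi-geodesic segments and Gromov hyperbolic spaces}, Geom. Dedicata 62 (1996).

\bibitem[BP03]{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003).

\bibitem[BM94]{BM} B. Bowditch and G. Mess, \emph{A $4$-dimensional Kleinian group}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem[Bow15]{Bow} L. Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J. 164 (2015).

\bibitem[Bra99]{Bra} N. Brady, \emph{Branched coverings of cubical complexes and subgroups of hyperbolic groups}, J. London Math. Soc. 60 (1999).

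\bibitem[CG86]{CG} J. Cheeger and M. Gromov, \emph{$L_2$-cohomology and group cohomology}, Topology 25 (1986).

\bibitem[Dah03]{Dah} F. Dahmani, \emph{Classifying spaces and boundaries for relatively hyperbolic groups}, Proc. London Math. Soc. 86 (2003).

\bibitem[Dod79]{Dod} J. Dodziuk, \emph{$L^2$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. 77 (1979).

\bibitem[Far98]{Farb} B. Farb, \emph{Relatively hyperbolic groups}, Geom. Funct. Anal. 8 (1998).

\bibitem[Gab02]{Gab} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

\bibitem[Ger96]{Ger} S. Gersten, \emph{Subgroups of word hyperbolic groups in dimension $2$}, J. London Math. Soc. 54 (1996).

\bibitem[GM08]{GM} D. Groves and J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem[Hou26]{Hou} Y. Hou, \emph{Accessible CAT$(-1)$ groups of critical exponent less than one}, arXiv:2609.00557.

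\bibitem[IMM23]{IMM2} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic $5$-manifolds that fiber over $S^1$}, Invent. Math. 231 (2023).

\bibitem[IMM24]{IMM1} G. Italiano, B. Martelli and M. Migliorini, \emph{Hyperbolic manifolds that fibre algebraically up to dimension $8$}, J. Inst. Math. Jussieu 23 (2024).

\bibitem[JL25]{JL} A. Jaikin-Zapirain and M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025).

\bibitem[Kap95]{Kap95} M. Kapovich, \emph{On the absence of Sullivan's cusp finiteness theorem in higher dimensions}, Amer. Math. Soc. Transl. Ser. 2, 163 (1995).

\bibitem[Kap09]{Kap09} M. Kapovich, \emph{Homological dimension and critical exponent of Kleinian groups}, Geom. Funct. Anal. 18 (2009).

\bibitem[KP91]{KP} M. Kapovich and L. Potyagailo, \emph{On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three}, Topology Appl. 40 (1991).

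\bibitem[KK21]{KK} D. Kielak and P. Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem[LW23]{LW} B. Liu and S. Wang, \emph{Cusps, Kleinian groups and Eisenstein series}, Forum Math. Sigma 11 (2023).

\bibitem[LW26]{LW26} B. Liu and S. Wang, \emph{Actions on CAT$(-1)$ spaces with critical exponent less than $1$}, arXiv:2608.18906.

\bibitem[Sco73]{Scott} G. P. Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. 6 (1973).

\bibitem[Sul79]{Sul79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979).

\bibitem[Sul81]{Sul81} D. Sullivan, \emph{A finiteness theorem for cusps}, Acta Math. 147 (1981).

\bibitem[Sul87]{Sul87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom. 25 (1987).

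\end{thebibliography}

\end{document}
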